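\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\let\P\relax
\DeclareMathOperator{\P}{\mathbb{P}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\TV}{TV}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Spanners and Connectivity in $O((\log\log n)^2)$ Rounds\\ of the Broadcast Congested Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Random shifts give a spanner of stretch $2k-1$ in $k$ rounds of short broadcasts. We show that exponentially fewer rounds suffice if every broadcast is heard by all vertices. In the Broadcast Congested Clique with messages of $O(\log n)$ bits, we make a spanner of stretch $O(\log n)$ known to all vertices in $O((\log\log n)^2)$ rounds, with high probability. This yields the connected components, a spanning forest, and an $O(\log n)$-approximation of all distances of an unweighted graph. Even for connectivity, the best previous bound known to us is $O(\log n/\log\log n)$ rounds (Jurdzi\'nski and Nowicki [SIROCCO'18]). For general $k$, we obtain stretch $2k-1$ in $O(\log k+1/\varepsilon)$ rounds with messages of $\tilde O(n^{(1+\varepsilon)/k})$ bits. In particular, polylogarithmic messages give stretch $O(\log n)$ in $O(\log\log n)$ rounds, for which Filtser, Kapralov, and Nouri [SODA'21] need $\log n$ rounds. The latter algorithm can be implemented with linear sketches over $\mathbb F_2$. We prove that its $O(\log k)$ rounds are optimal for such sketches, and optimal up to a factor $O(\log\log k)$ for arbitrary linear sketches.
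\end{abstract}

\section{Introduction}
Sparse subgraphs that approximately preserve distances are a basic building block of distributed graph algorithms. A subgraph $H$ of $G=(V,E)$ is a \emph{spanner} of stretch $\alpha$ if $\dist_H(u,v)\le\alpha\cdot\dist_G(u,v)$ for all $u,v\in V$. It suffices to check this for the edges of $G$. Graphs are unweighted unless stated otherwise.

Forster, Gr\"osbacher, and de Vos \cite{FGV21}, building on \cite{MPX13,MPVX15,EN19}, use random shifts to compute a spanner of stretch $2k-1$ and expected size $O(n^{1+1/k})$ in $k$ rounds. In each round, a vertex sends one message of $O(\log n)$ bits, the same to all its neighbors. In the CONGEST model $\Omega(k)$ rounds are necessary, since information advances only one hop per round \cite{DGPV08}. We ask how many rounds of broadcasts are needed when this obstacle is removed.

\begin{definition}
In the \emph{Broadcast Congested Clique} $\mathrm{BCC}(B)$, the vertex set is $V=\{1,\dots,n\}$, and each vertex $u$ knows its neighborhood $N(u)$. In every round, each vertex writes $B$ bits on a board that all vertices read. An object is \emph{public} if it is determined by the board and the shared random bits.\footnote{By Newman's argument \cite{Newman91}, a fixed list of $\mathrm{poly}(n)$ random strings suffices for all graphs. Hence our spanner algorithms can do without shared randomness, using one extra round in which a vertex announces a random index into this list.} The standard model has $B=O(\log n)$.
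\end{definition}

The model is also known as simultaneous communication, or distributed sketching. Fast spanner algorithms exist for the unicast Congested Clique and for massively parallel computation \cite{BDGMN21,DFKL21,CZ22,FHO22}. They rely on routing, or on aggregating the information of a whole cluster. In the broadcast model, however, an edge can be reported only by its two endpoints, so a small dense subgraph cannot use the bandwidth of the rest of the graph. Filtser, Kapralov, and Nouri \cite{FKN21} point out this difficulty. With polylogarithmic messages, they obtain stretch $O(n^{2/g}\log n)$ in $g$ rounds. All earlier algorithms known to us with such messages need $\Omega(\log n/\log\log n)$ rounds to reach polylogarithmic stretch.

Our main result is an exponential improvement, which holds already in the standard model.

\begin{theorem}\label{thm:main}
There is an algorithm in $\mathrm{BCC}(O(\log n))$ that runs in $O((\log\log n)^2)$ rounds and, with high probability, makes public a spanner of stretch $O(\log n)$ with $O(n(\log\log n)^2)$ edges.
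\end{theorem}

\subparagraph*{Connectivity and Low Diameter Decompositions}
A spanner preserves the connected components, whose complexity in this model has been studied in its own right. Bor\r{u}vka's algorithm finds them in $O(\log n)$ rounds. Jurdzi\'nski and Nowicki \cite{JN18} improved this to $O(\log n/\log\log n)$ rounds with a deterministic algorithm, and we are not aware of a faster randomized one. The sketches of Ahn, Guha, and McGregor \cite{AGM12} need a single round, but a spanning forest in one round requires messages of $\Omega(\log^3n)$ bits \cite{NY19}.

\begin{corollary}\label{cor:apps}
In $O((\log\log n)^2)$ rounds of $\mathrm{BCC}(O(\log n))$, with high probability, all vertices learn the connected components, a spanning forest, and an $O(\log n)$-approximation of all distances. Given $\beta\in(0,1]$, they can then sample, without further communication, a partition into clusters of strong diameter $O(\beta^{-1}\log^2n)$ that cuts each edge with probability at most $\beta$.
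\end{corollary}

\subparagraph*{Spanners of Stretch $2k-1$}
Under the girth conjecture, a spanner of stretch $2k-1$ may need $\Omega(n^{1+1/k})$ edges. Publishing it in few rounds then takes messages of roughly $n^{1/k}$ bits. With slightly longer messages, we replace the $k$ rounds of \cite{FGV21} by $O(\log k)$ rounds. The messages can be chosen to be of the following form.

\begin{definition}
A protocol in $\mathrm{BCC}(B)$ is \emph{linear} if in each round every vertex $u$ writes $\sum_{v\in N(u)}a_{u,v}$. Here the $a_{u,v}$ lie in an abelian group of order at most $2^B$. The group and these coefficients are determined by $u$, the shared random bits, and the earlier rounds. The protocol is \emph{binary} if all groups are vector spaces over $\mathbb F_2$.
\end{definition}

\begin{theorem}\label{thm:general}
For $2\le k\le\log n$ and $\varepsilon\in(0,1]$, there is a binary protocol with $O(\log k+1/\varepsilon)$ rounds and messages of $O(n^{(1+\varepsilon)/k}\log^4n)$ bits that, with high probability, makes public a spanner of stretch $2k-1$ with $O(\varepsilon^{-1}n^{1+(1+\varepsilon)/k}\log^2n)$ edges.
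\end{theorem}

For weights in $\{1,\dots,W\}$, one can treat the classes $[2^j,2^{j+1})$ in parallel. This doubles the stretch and multiplies the message length and the size by $O(\log 2W)$.

\subparagraph*{Lower Bounds}
For a single round, \cite{FKN21} conjectured that linear sketches need polynomial stretch. Chen, Khanna, and Li \cite{CKL22} proved this for real-valued vertex sketches of graphs with nearly uniform weights. We prove a lower bound for many adaptive rounds, on unweighted graphs.

\begin{theorem}\label{thm:lower}
Let $\alpha\ge4$ and $K=\log n/\log(\alpha B)$. Consider a protocol in $\mathrm{BCC}(B)$ that, with probability at least $2/3$, makes public a spanner of stretch $\alpha$, or an $\alpha$-approximation of all distances. If it is binary, it needs $\Omega(\log K)$ rounds. If it is linear, it needs $\Omega(\log K/\log\log\alpha)$ rounds.
\end{theorem}

For the parameters of Theorem~\ref{thm:general} we have $K=\Omega(\min\{k,\log n/\log\log n\})$. Thus, for constant $\varepsilon$, the round complexity of binary protocols is $\Theta(\log k)$. We do not prove a lower bound for non-linear protocols.

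\subsection*{Technical Overview}
We maintain the graph $H$ of public edges, and call an edge \emph{open} if $H$ has no short path between its endpoints. Publishing a random sample of the open edges reduces their number, as in \cite{KKT95,LMSV11,FKN21}. Contracting stars before sampling reduces it much faster \cite{DFKL21,CZ22,FHO22}. For us the number of open edges is the wrong measure, because the survivors may form a small dense subgraph. We have to make progress in \emph{every} subgraph at once. To this end we maintain an orientation of the open edges of out-degree $d$. We reduce $d$ to roughly $d^{30/31}$ in six rounds, with $O(\log n)$ bits per vertex.

The first step bounds the in-degrees. Every vertex $u$ publishes a random pair of its out-neighbors. Afterwards, the pairs of out-neighbors that are still far apart form a sparse multigraph, so the vertices can be ordered with few such pairs pointing forward. Now $u$ publishes an edge to an out-neighbor that is late in this order. If an edge from $u$ to an earlier vertex $v$ stays open, we charge it to one of the few forward pairs of $v$.

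The second step treats a graph of bounded degree. We sample centers and apply the first step to the edges leading to them. Although each vertex reports only $O(1)$ edges, \emph{each} center ends up close to all but a few of its neighbors. Every dense subgraph is mostly dominated by few centers, so it can be analyzed as if we had contracted stars chosen specifically for it. The third step computes a new orientation.

These steps stall at polylogarithmic degree. From there, we sample edges at doubling rates and show that the part of a sample that cannot be decoded directly consists of components of logarithmic size.

For the lower bound, we join every two vertices of a small instance by a long random gadget. The gadgets hide the instance from the first round, and do not change short distances. This eliminates one round.

\section{The Sparsification Algorithm}\label{sec:alg}
Logarithms are binary and $n$ is sufficiently large. \emph{With high probability} (w.h.p.) means with probability at least $1-n^{-c}$ for any prescribed constant $c$, and $C$ is a sufficiently large constant depending on $c$. Fix an integer $\kappa\ge1$ and set
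\[L:=Cn^{1/\kappa}\log n.\]
We write $H$ for the graph of the edges revealed so far. An edge $uv\in E$ is \emph{open} if $\dist_H(u,v)>14\kappa-5$. A subgraph is \emph{selectable} if it equals $E\cap P$ for a public set $P$ of pairs. Every vertex knows its edges in such a subgraph, and the open edges are an example. A \emph{public orientation} assigns a direction to every pair.

A multigraph has \emph{density} at most $D$ if every vertex set $S$ spans at most $D|S|$ edges. By repeatedly removing a vertex of minimum degree, we then get an order in which each vertex has at most $2D$ edges to later vertices.

We use Chernoff's bounds in the following form. A sum of independent indicators with mean at most $\mu$ exceeds $2\mu$ with probability at most $e^{-\mu/3}$. If its mean is at least $\mu$, it is at most $\mu/2$ with probability at most $e^{-\mu/8}$.

\subsection{Sampling and Peeling}
Let $X\subseteq N(u)$ and $|X|\le d$. A \emph{$d$-draw} from $X$ keeps each element independently with probability $1/d$, and announces a uniformly random kept element, if there is one. Each element is announced with probability $(1-(1-1/d)^{|X|})/|X|$, which lies in $[\frac1{2d},\frac1d]$. The corresponding edge joins $H$. All draws are independent.

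Let $M$ be a multigraph on $V$. A random set $M'$ of its edges is a \emph{sample of rate $p$} if there is a high-probability event $\mathcal E$ such that
\[\P[\mathcal E\text{ and }M'\cap Q=\emptyset]\le e^{-p|Q|}\qquad\text{for every set $Q$ of edges of $M$.}\]
An edge of $M$ is \emph{far} if its endpoints have distance more than $2\kappa-1$ in $M'$.

Recall that every graph on $t$ vertices has a spanner of stretch $2\kappa-1$ with at most $c_0t^{1+1/\kappa}$ edges, for an absolute constant $c_0$ \cite{ADDJS93,FGV21}. This gives a version of the usual sampling lemma for all subgraphs at once.

\begin{lemma}\label{lm:far}
For a sample of rate $p$, the far edges have density at most $L/(16p)$, w.h.p.
\end{lemma}
\begin{proof}
Let $S$ be a set of $t$ vertices, and let $F$ be a simple graph on $S$ with at most $c_0tn^{1/\kappa}$ edges. Let $Q(S,F)$ consist of the edges of $M$ inside $S$ whose endpoints have distance more than $2\kappa-1$ in $F$. If $|Q(S,F)|>Lt/(16p)$, then the probability that $\mathcal E$ holds and $M'$ misses $Q(S,F)$ is at most $e^{-Lt/16}$. There are at most $n^{t+2c_0tn^{1/\kappa}}$ pairs $(S,F)$ with $|S|=t$. So w.h.p.\ $M'$ meets all of these large sets.

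Given $S$, let $F$ be a sparse spanner of $M'[S]$. Then $M'$ misses $Q(S,F)$, and $Q(S,F)$ contains all far edges inside $S$.
\end{proof}

The \emph{$s$-peeling} of a graph $J$ is defined by $V_1=V$ and $V_{i+1}=\{v\in V_i:|N_J(v)\cap V_i|>s\}$. The set at which it stabilizes is the \emph{core}. The next lemma is essentially due to Becker et al.\ \cite{BMNRST11}. Appendix~\ref{app} contains a proof.

\begin{lemma}\label{lm:peel}
Let $J$ be selectable. One binary round with messages of $O(s\log n)$ bits makes public, w.h.p., the $s$-peeling of $J$ and all edges of $J$ that do not lie inside the core.
\end{lemma}

\subsection{Bounding the In-Degrees}
The following lemma is the heart of the algorithm. The edges from $u$ into $T_u$ are postponed to the next phase.

\begin{lemma}\label{lm:wedge}
Let $1\le\delta\le d$. Suppose each vertex $u$ has a set $X(u)=N(u)\cap S_u$ with $S_u$ public and $|X(u)|\le d$. Two rounds of $\mathrm{BCC}(O(\log n))$ produce public sets $T_u$ such that, w.h.p.,
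\begin{enumerate}
\item[(a)] $|X(u)\cap T_u|\le L\delta$ for all $u$, and $X(u)\cap T_u=\emptyset$ if $\delta=1$;
\item[(b)] for every $v$, at most $L^2d^2/\delta$ vertices $u$ satisfy $v\in X(u)\setminus T_u$ and $\dist_H(u,v)>4\kappa-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{wedge} is a triple $(v,u,v')$ with distinct $v,v'\in X(u)$. Let $M$ be the multigraph with one edge $vv'$ for each wedge. In the first round, each $u$ makes four $d$-draws from $X(u)$ and announces a random color $\chi(u)\in\{0,1\}$.

The first two draws of $u$ produce each of its wedges with probability at least $1/(4d^2)$. These events are disjoint for one $u$, and different vertices are independent. So we get a sample of $M$ of rate $1/(4d^2)$. By Lemma~\ref{lm:far}, the far wedges have density at most $Ld^2$. A wedge that is not far has $\dist_H(v,v')\le4\kappa-2$. We fix the first two draws from now on.

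\emph{Levels.} If the last two draws of $u$ form a far wedge $(v,u,v')$, we say that $u$ casts a \emph{vote} of color $\chi(u)$ from $v$ to $v'$. Take an order in which every vertex has at most $2Ld^2$ far wedges to later vertices. Each wedge is cast with probability at most $1/d^2$, so w.h.p.\ at most $4L$ of these wedges are cast per vertex. Hence the votes have density at most $4L$.

For each color $j$, set $V^j_1=V$, and let $V^j_{i+1}$ consist of the $v\in V^j_i$ with more than $8L$ votes of color $j$ from $v$ into $V^j_i$. Each step removes at least half of the remaining vertices. Let $\lev_j(v)\le\log n+1$ be the last $i$ with $v\in V^j_i$. These levels are public. We claim that w.h.p., for all $v$ and $j$,
\begin{equation}\label{eq:levels}
\bigl|\{\text{far wedges }(v,u,v'):\chi(u)\ne j,\ \lev_j(v')\ge\lev_j(v)\}\bigr|\le128Ld^2.
\end{equation}

Fix $v$ and $j$. Let $\tilde V_i$ be the sets obtained by the same process if $v$ is never removed. Then $\tilde V_i=V^j_i$ for $i\le\lev_j(v)$. The sets $\tilde V_i$ depend only on the votes of color $j$ that do not start at $v$. Condition on these votes and on who cast them, and let $I$ be the set of vertices that cast none of them. The set $I$ contains every $u$ with $\chi(u)\neq j$.

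Under this conditioning the vertices in $I$ are still independent. Each far wedge $(v,u,v')$ with $u\in I$ is cast in color $j$ with probability at least $1/(8d^2)$, since this outcome is contained in the event $u\in I$. Suppose more than $128Ld^2$ of these wedges have $v'\in\tilde V_i$. Then w.h.p.\ more than $8L$ of them are cast in color $j$, which rules out $\lev_j(v)=i$. A union bound over $v$, $j$, and $i$ proves \eqref{eq:levels}.

\emph{The second round.} Vertex $u$ uses the levels of the color opposite to its own, so let $\lambda_u=\lev_{1-\chi(u)}$. It keeps each element of $X(u)$ independently with probability $1/\delta$, and announces a kept element $a(u)$ that maximizes $\lambda_u$. Set $T_u=\{v:\lambda_u(v)>\lambda_u(a(u))\}$, and $T_u=V$ if nothing is kept.

Sort $X(u)$ by decreasing $\lambda_u$. The set $X(u)\cap T_u$ is a prefix without kept elements. It is longer than $L\delta$ with probability at most $e^{-L}$, and it is empty if $\delta=1$. This proves (a).

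For (b), let $u$ be as in the statement. Then $a(u)\ne v$, and the wedge $(v,u,a(u))$ is far, since otherwise $\dist_H(u,v)\le1+(4\kappa-2)$. Moreover, $\lambda_u(a(u))\ge\lambda_u(v)$. By \eqref{eq:levels}, there are at most $256Ld^2$ far wedges $(v,u,v')$ with $\lambda_u(v')\ge\lambda_u(v)$. For each of them independently, $u$ keeps $v'$ with probability $1/\delta$. So w.h.p.\ this happens for at most $512Ld^2/\delta\le L^2d^2/\delta$ of them.
\end{proof}

\subsection{Reducing the Density}
Next, we turn a bound on the degree into a polynomially smaller bound on the density. The analysis describes a dense subgraph by a small dominating set, an idea familiar from the container method \cite{KW82}.

\begin{lemma}\label{lm:density}
Let $R$ be selectable, with maximum degree at most $\Delta$, where $\Delta\geq2$. After three rounds of $\mathrm{BCC}(O(\log n))$, the open edges of $R$ have density at most $\theta:=L^4\Delta^{7/8}$, w.h.p.
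\end{lemma}
\begin{proof}
Neighborhoods in this proof refer to $R$. Let $Z$ be a public set of \emph{centers}, which contains each vertex independently with probability $q=\Delta^{-3/4}$. Set $Z(u)=N(u)\cap Z$ and $g=L\Delta^{1/4}$. W.h.p.\ we have $|Z(u)|\le g$ for all $u$. Also w.h.p., for all $Y,A\subseteq V$,
\begin{equation}\label{eq:centers}
N(Y)\cap N(A)\cap Z=\emptyset\quad\Longrightarrow\quad|N(Y)\cap N(A)|\le(|Y|+|A|)L/q.
\end{equation}
Indeed, there are at most $(2n)^t$ pairs with $|Y|+|A|=t$, and each violates \eqref{eq:centers} with probability at most $e^{-Lt}$. Fix such a set $Z$.

\emph{Attaching to centers.} Apply Lemma~\ref{lm:wedge} with $X(u)=Z(u)$, $d=g$, and $\delta=1$. Call $u$ \emph{bad for} $z\in Z(u)$ if $\dist_H(u,z)>4\kappa-1$. At most $L^2g^2$ vertices are bad for each center.

\emph{Connecting centers.} Let $M$ be the multigraph with one edge $zz'$ for each walk $(z,u,v,z')$ in $R$ between distinct centers. In the third round, each $u$ makes a $\Delta$-draw from $N(u)$ and two $g$-draws from $Z(u)$. The walk $(z,u,v,z')$ is sampled if the first two draws of $u$ are $v$ and $z$, and the last draw of $v$ is $z'$. Its three edges are then in $H$.

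We claim that this is a sample of rate $1/(16L\Delta g^2)$. Let $\mathcal E$ be the high-probability event that no vertex is the result of more than $L$ first draws. Fix a set $Q$ of walks. If the first two draws of $u$ are $v$ and $z$, let
\[w_u=\frac{|\{z':(z,u,v,z')\in Q\}|}{2g},\]
and let $w_u=0$ if one of these draws announces nothing. The $w_u$ are independent, lie in $[0,1]$, and satisfy $\sum_u\E w_u\ge|Q|/(8\Delta g^2)$. Given the first two draws of all vertices, the last draw of $v$ completes a walk of $Q$ with probability at least the maximum of $w_u$ over the $u$ that drew $v$. On $\mathcal E$, these maxima sum to at least $\sum_uw_u/L$. Hence
\[\P[\mathcal E\text{ and no walk of $Q$ is sampled}]\le\prod_u\E e^{-w_u/L}\le\prod_ue^{-\E w_u/(2L)}\le e^{-|Q|/(16L\Delta g^2)}.\]
By Lemma~\ref{lm:far}, the far walks have density at most $L^2\Delta g^2$.

\emph{Counting.} The rest of the proof is deterministic. Suppose the lemma fails, and let $U$ be a minimal set that spans more than $\theta|U|$ open edges of $R$. By minimality, every vertex of $U$ has more than $\theta$ neighbors in $U$. So for any subset of $U$, some vertex is adjacent to at least a $\theta/|U|$ fraction of it. A greedy choice gives a set $Y$ with $|Y|\le L|U|/\theta$ and $U\subseteq W:=N(Y)$. Note that $|W\cap Z|\le g|Y|$.

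Let $A$ be the set of vertices of $U$ without a neighbor in $W\cap Z$. Starting from $A'=\emptyset$, add a vertex of $A$ to $A'$ as long as one has at least $\theta/2$ neighbors in $W\setminus N(A')$. At the end, let $W'=W\cap N(A')$. Then $|A'|\le2|W'|/\theta$, and $W'$ contains no center. Since $2L/(q\theta)\le1/2$, property \eqref{eq:centers} gives $|W'|\le2L|Y|/q$. Thus the number of edges of $R$ inside $U$ with an endpoint in $A$ is at most
\[\theta|U|/2+\Delta|W'|\le\theta|U|/2+2L\Delta^{7/4}|Y|.\]

For $u\in U\setminus A$, fix a neighbor $z_u\in W\cap Z$. At most $L^2g^2|W\cap Z|$ vertices $u$ are bad for $z_u$, and each has at most $\Delta$ edges. Consider any other open edge $uv$ of $R$ inside $U\setminus A$. Then $z_u\ne z_v$ and the walk $(z_u,u,v,z_v)$ is far, since otherwise
\[\dist_H(u,v)\le2(4\kappa-1)+3(2\kappa-1)=14\kappa-5.\]
There are at most $L^2\Delta g^2|W\cap Z|$ far walks between centers in $W$. So $U\setminus A$ spans at most $2L^2\Delta g^3|Y|=2L^5\Delta^{7/4}|Y|$ open edges of $R$. In total, $U$ spans at most
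\[\frac{\theta|U|}2+4L^5\Delta^{7/4}\cdot\frac{L|U|}\theta=\Bigl(\frac12+\frac4{L^2}\Bigr)\theta|U|<\theta|U|\]
of them, a contradiction.
\end{proof}

\subsection{Computing an Orientation}
It is known that peeling a random sample gives an approximate degeneracy order \cite{FT16}. We need a version with constant $s$, so that the messages stay short.

\begin{lemma}\label{lm:orient}
Let $\Delta\ge2$ and $\theta\ge1$. Let $R$ be selectable, with maximum degree at most $\Delta$ and density at most $\theta$. One round of $\mathrm{BCC}(O(\log n))$ gives, w.h.p., a public orientation in which $R$ has out-degree at most $L\theta\Delta^{1/16}$.
\end{lemma}
\begin{proof}
Using shared randomness, put each edge of $R$ into $J$ independently with probability $p=1/(\theta\Delta^{1/16})$. Apply Lemma~\ref{lm:peel} with $s=96$. Orient each pair towards the vertex that is removed later, where the core comes last and ties are broken by identifiers.

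First consider the vertices outside the core. Fix $i$ and condition on $V_1=S_1,\dots,V_i=S_i$ and on all edges of $J$ that do not lie inside $S_i$. For the edges inside $S_i$, this condition only imposes lower bounds on degrees, so it is an increasing event. The event that $v\in S_i$ has at most $96$ neighbors in $J[S_i]$ is decreasing. By Harris' inequality \cite{Harris60}, an increasing and a decreasing event are negatively correlated under a product measure. Hence, if $v$ has more than $L/p$ neighbors in $R[S_i]$, it is removed in step $i$ with probability at most $e^{-L/8}$. By a union bound over $v$ and $i\le n$, all removed vertices have out-degree at most $L/p$.

Now consider a component, with $t$ vertices, of the subgraph of $R$ induced by the core. It spans at least $48t$ edges of $J$. There are at most $n\Delta^{2t}$ connected $t$-sets in $R$, since each is the vertex set of a walk of length $2(t-1)$. Each of them spans $48t$ edges of $J$ with probability at most $(e\theta p/48)^{48t}\le\Delta^{-3t}$. So w.h.p.\ all these components have at most $L$ vertices, and the vertices of the core have out-degree at most $L$.
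\end{proof}

\subsection{Running Time}
One \emph{phase} consists of the three steps above and takes six rounds. It adds $O(n)$ edges to $H$.

\begin{lemma}\label{lm:phases}
After $i\le n$ phases there is, w.h.p., a public orientation in which the open edges have out-degree at most $d_i:=L^{279}n^{(30/31)^i}$.
\end{lemma}
\begin{proof}
For $i=0$ any orientation works. For the next phase, write $d=d_i$. Apply Lemma~\ref{lm:wedge} with $\delta=d^{30/31}$, where $X(u)$ consists of the heads of the open edges leaving $u$. The pairs $u\to v$ with $v\in T_u$ keep their direction. They contribute at most $L\delta$ to each out-degree.

The other edges that are still open form a selectable graph $R$. It has out-degree at most $d$ and in-degree at most $L^2d^{32/31}$, so its degrees are at most $\Delta:=L^3d^{32/31}$. We apply Lemma~\ref{lm:density} to $R$, and Lemma~\ref{lm:orient} to the edges of $R$ that remain open. This orients them with out-degree at most $L^5\Delta^{15/16}\le L^8d^{30/31}$. The total out-degree is at most $L^9d^{30/31}=d_{i+1}$.
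\end{proof}

\section{Constructing a Spanner}
\subsection{Messages of Logarithmic Length}
Set $\kappa=\lceil\log n\rceil$, so that $L=O(\log n)$. After $O(\log\log n)$ phases, the out-degree is at most $d=2L^{279}$. We apply Lemma~\ref{lm:wedge} once more, with $\delta=1$. Afterwards, the open edges form a graph $R_0$ of maximum degree at most $d+L^2d^2$. Let $\Delta$ be the next power of two, and let $s=\lceil C\log\Delta\rceil=O(\log\log n)$.

For $i=0,\dots,\log\Delta$, we do the following. Using shared randomness, put each edge of $R_i$ into $J_i$ independently with probability $p_i=2^i/\Delta$, and make $J_i$ public. Let $R_{i+1}$ consist of the edges of $R_i$ whose endpoints have distance more than $2\kappa-1$ in $J_i$. To publish $J_i$ quickly, we use a shattering argument in the style of \cite{BEPS16}.

\begin{lemma}\label{lm:shatter}
W.h.p., each $J_i$ has $O(sn)$ edges and can be made public in $O(\log\log n)$ rounds of $\mathrm{BCC}(O(\log n))$.
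\end{lemma}
\begin{proof}
Let $\mathcal S$ consist of $V$ and all sets of at least $L$ vertices that are connected in $R_0$. It contains at most $n\Delta^{2t}$ sets of size $t$. We show by induction that w.h.p., for every $i$ and every $S\in\mathcal S$ with $|S|=t$,
\begin{equation}\label{eq:shatter}
|R_i[S]|\le\frac{st}{8p_i}\qquad\text{and}\qquad|J_i[S]|<\frac{st}2.
\end{equation}
The first bound holds for $i=0$, as $|R_0[S]|\le\Delta t/2$. Given the first bound, $|J_i[S]|$ has mean at most $st/8$. So the second bound fails with probability at most $(e/4)^{st/2}$.

For the step from $i$ to $i+1$, we repeat the proof of Lemma~\ref{lm:far} with a smaller union bound. The graph $J_i[S]$ has a spanner $F\subseteq R_0[S]$ of stretch $2\kappa-1$ with at most $2c_0t$ edges. There are at most $(e\Delta)^{2c_0t}$ candidates for $F$. Suppose a candidate leaves more than $st/(8p_{i+1})$ edges of $R_i[S]$ with endpoints at distance above $2\kappa-1$. Then $J_i$ misses all these edges with probability at most $e^{-st/16}$. So, except with probability $(e\Delta)^{2c_0t}e^{-st/16}$, no such candidate is a spanner of $J_i[S]$, and the first bound holds for $i+1$. For large $C$, the failure probabilities of one step sum to at most $\sum_{t\ge L}n\Delta^{-t}$. This proves \eqref{eq:shatter}, and $S=V$ gives the size bound.

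We apply Lemma~\ref{lm:peel} to $J_i$, spreading the message over $O(s)$ rounds. Only the edges inside the core remain unknown. They form components of minimum degree above $s$, which have fewer than $L$ vertices by \eqref{eq:shatter}.

We find these components with Bor\r{u}vka's algorithm. Starting from singletons, each vertex announces one such edge that leaves its current fragment, if there is one, and fragments are merged along the announced edges. This takes $O(\log L)$ rounds. Finally, each vertex writes its adjacency vector within its component, which has fewer than $L=O(\log n)$ bits.
\end{proof}

In the last step we have $p_i=1$, so no edge remains. Thus the endpoints of every edge have distance at most $14\kappa-5$ in $H$. There are $O(\log\log n)$ steps, and Lemmas~\ref{lm:phases} and~\ref{lm:shatter} give our main result.

\begingroup
\def\thetheorem{\ref{thm:main}}
\begin{theorem}[Restated]
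There is an algorithm in $\mathrm{BCC}(O(\log n))$ that runs in $O((\log\log n)^2)$ rounds and, with high probability, makes public a spanner of stretch $O(\log n)$ with $O(n(\log\log n)^2)$ edges.
\end{theorem}
\addtocounter{theorem}{-1}
\endgroup

\subsection{Stretch $2k-1$}
\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $R$ be the current set of edges whose endpoints have distance more than $2k-1$ in $H$. If $k\ge7$, set $\kappa=\lfloor k/7\rfloor$ and run $\lceil\log_{31/30}k\rceil$ phases. Since $14\kappa-5\le2k-1$, Lemma~\ref{lm:phases} shows that $R$ has density at most
\[D=n^{O(1/k)}(C\log n)^{279}.\]
If $k<7$, this holds from the start with $D=n$.

Set $L'=Cn^{1/k}\log n$ and $\gamma=Cn^{\varepsilon/k}\log n$. In each further round, we sample the edges of $R$ independently with probability $p=\min\{1,L'\gamma/D\}$. Take an order in which every vertex has at most $2D$ edges of $R$ to later vertices. W.h.p.\ at most $4L'\gamma$ of them are sampled per vertex. So for $s=\lceil4L'\gamma\rceil$ the sample has an empty core, and Lemma~\ref{lm:peel} makes all of it public.

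If $p=1$, we are done. Otherwise, Lemma~\ref{lm:far} with $k$ in place of $\kappa$ lets us replace $D$ by $L'/p=D/\gamma$. Hence we finish after $O(1/\varepsilon)$ such rounds. Each adds at most $sn$ edges and uses messages of $O(s\log n)$ bits. Appendix~\ref{app} shows that the phases have a binary implementation with messages of $O(\log^4n)$ bits.
\end{proof}

\subsection{Constructing a Low Diameter Decomposition}
\begin{proof}[Proof of Corollary~\ref{cor:apps}]
Let $H$ be the spanner of Theorem~\ref{thm:main}, of stretch $\alpha=O(\log n)$. The components, the forest, and the distances are computed locally from $H$.

For $\beta'\in(0,1]$, the random shift algorithm \cite{FGV21} partitions a graph into clusters of strong diameter $O(\log n/\beta')$, and cuts each edge with probability at most $\beta'$. All vertices run it on $H$ with $\beta'=\beta/\alpha$ and the same random bits. An edge of $G$ is cut only if one of the at most $\alpha$ edges on its path in $H$ is cut. Strong diameters in $G$ are at most those in $H$.
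\end{proof}

\section{A Lower Bound for Linear Sketches}
We consider the following weaker task, called \emph{separation}: make public a set of pairs that contains all edges and no pair at distance more than $\alpha$. Both outputs in Theorem~\ref{thm:lower} solve it. We first construct a gadget that hides one edge from one round, and then use it to eliminate rounds.

\subsection{Hiding an Edge}
Fix one linear round with messages of $B$ bits. For an edge set $X$, let $\sigma(X)$ be the vector of all messages. Then $\sigma(X)=\sum_{e\in X}\sigma(e)$, and $\sigma(e)$ vanishes outside the endpoints of $e$.

\begin{definition}
A \emph{mask} is a graph $F$ with terminals $x,y$ at distance more than $\alpha$. Let $\pi\colon V(F)\to V$ be a uniformly random injection, and let $X$ be a uniformly random subset of the edges of $\pi(F)$. The mask is \emph{$\eta$-hiding} if, for every round $\sigma$ of the kind considered,
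\[\E_\pi\TV\bigl(\sigma(X),\ \sigma(X)+\sigma(\pi(xy))\bigr)\le\eta.\]
Here $\TV$ is the total variation distance between the two distributions for fixed $\pi$.
\end{definition}

Let $\ell=\lfloor\log\alpha\rfloor+1$ and $\eta\in(0,1)$. For binary rounds we use a chain of cliques, a type of instance proposed in \cite{FKN21} and analyzed in \cite{CKL22}.

\begin{lemma}\label{lm:binary}
For binary rounds, there are a number $\mu=(\alpha B/\eta)^{O(1)}$ and a mask with at most $\mu$ vertices that is $\eta$-hiding whenever $n\ge\mu$.
\end{lemma}
\begin{proof}
Let $b=\lceil C\alpha B/\eta\rceil$ and $\mu=5b^3$. The mask has layers $W_0,\dots,W_{2^\ell}$, each consisting of $b$ blocks of $b-2$ vertices. Two vertices are adjacent if their layers are equal or consecutive. The terminals lie in the first and the last layer. The vector $\sigma(X)$ is uniform on the span $\Sigma$ of $\{\sigma(e):e\in\pi(F)\}$. So it suffices to show that $\sigma(\pi(xy))\in\Sigma$ with probability at least $1-\eta$.

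Let $P_0$ be the set of all pairs of $V$. A $(b-2)$-set $Y$ disjoint from $e$ is a \emph{$j$-witness} for $e$ if $\sigma(e)$ is spanned by the $\sigma(f)$ with $f\in P_j\setminus\{e\}$ and $f\subseteq Y\cup e$. Let $P_{j+1}$ consist of the $e\in P_j$ for which at least half of these sets $Y$ are $j$-witnesses.

Among the pairs of $P_j$ inside a $b$-set, those not spanned by the others are linearly independent. So there are at most $bB$ of them. Averaging over all $b$-sets shows that $P_j\setminus P_{j+1}$ contains at most a $2bB/\binom b2$ fraction of all pairs. Hence $\pi(xy)\notin P_\ell$ with probability at most $4B\ell/(b-1)$.

Let $i$ be a multiple of $2^{j+1}$, and consider a pair between $W_i$ and $W_{i+2^{j+1}}$ whose image $e$ lies in $P_{j+1}$. Reveal the images of the blocks of $W_{i+2^j}$ one by one. A uniform $(b-2)$-subset of $V\setminus e$ meets the earlier blocks with probability at most $b^3/(n-2)\le1/4$. So each block is a $j$-witness with conditional probability at least $1/4$. Thus, except with probability $2^\ell b^4(3/4)^b$, all such pairs, for all $i$ and $j$, have a witness in their middle layer.

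In that case, induction on $j$ shows the following. If $i$ is a multiple of $2^j$ and $e\in P_j$ joins $\pi(W_i)$ and $\pi(W_{i+2^j})$, then $\sigma(e)\in\Sigma$. The case $j=\ell$ is the claim, and the two failure probabilities sum to at most $\eta$.
\end{proof}

Over other groups $\sigma(X)$ need not be uniform on a subgroup, and small errors could add up over the many edges of a clique. We avoid this by replacing the edges in random order, averaging as in the proof of Han's inequality \cite{Han78}.

\begin{lemma}\label{lm:linear}
For linear rounds, there are a number $\mu=(B\ell^\ell/\eta)^{O(\ell)}$ and a mask with at most $\mu$ vertices that is $\eta$-hiding whenever $n\ge\mu$.
\end{lemma}
\begin{proof}
Let $b=\lceil(8B(6\ell)^\ell/\eta^2)^2\rceil$, $m=\binom b2$, and $\mu=b^{2\ell}$. Let $F_0$ be the edge $xy$. To obtain $F_{j+1}$, take a clique on $b$ vertices including $x$ and $y$, delete $xy$, and replace each other edge by its own copy of $F_j$. The mask is $F_\ell$. Its terminals have distance $2^\ell>\alpha$, and it has at most $\mu$ vertices.

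For a set $S$ of pairs, let $h(S)$ be the entropy of $\sigma(X)$ for a uniformly random $X\subseteq S$. Write $h(A\mid S)=h(A\cup S)-h(S)$. For $e\notin S$, the value $h(e\mid S)$ is the mutual information between $\sigma(X)$ and the indicator of $e\in X$, for uniform $X\subseteq S\cup\{e\}$. Enlarging $S$ adds independent noise to $\sigma(X)$, so it cannot increase this value. Hence $h$ is monotone and submodular. Let $\epsilon_j=\E_\pi h(\pi(xy)\mid\pi(F_j))$, so that $\epsilon_0=0$.

Take a clique on $b$ vertices, attach a separate copy $F^f$ of $F_j$ to the endpoints of every edge $f$, and embed this graph uniformly at random in $V$. Let $f_1,\dots,f_m$ be the clique edges in random order. Set
\[A_r=\{f_1,\dots,f_r\},\qquad S_r=\bigcup_{i>r}F^{f_i},\qquad D_r=\E h(A_r\mid S_r).\]
Only $b$ messages depend on the clique, so $D_m\le bB$. Also $D_1=\epsilon_{j+1}$, since $S_1$ is a uniformly embedded copy of $F_{j+1}$ with terminal pair $f_1$. For $r\geq2$, monotonicity and submodularity give
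\begin{align*}
h(A_{r-1}\mid S_{r-1})&\le h(f_r\mid S_{r-1})+h(A_{r-1}\mid S_{r-1}\cup\{f_r\})\\
&\le h(f_r\mid F^{f_r})+h(A_r\mid S_r)-h(f_r\mid S_r).
\end{align*}
Given the embedding and $A_r$, the edge $f_r$ is uniform in $A_r$. So subadditivity gives $\E h(f_r\mid S_r)\ge D_r/r$. Taking expectations and dividing by $r-1$, we get
\[\frac{D_{r-1}}{r-1}\le\frac{D_r}r+\frac{\epsilon_j}{r-1}.\]
Summing over $r$ yields $\epsilon_{j+1}\le2B/(b-1)+3\epsilon_j\ln b$. Using $\ln b\le2\ell b^{1/(2\ell)}$, we conclude
\[\epsilon_\ell\le\frac{4B}b(3\ln b)^\ell\le\frac{4B(6\ell)^\ell}{\sqrt b}\le\frac{\eta^2}2.\]
By the inequalities of Pinsker and Jensen, the expected total variation distance is at most $\sqrt{2\epsilon_\ell}\le\eta$.
\end{proof}

\subsection{Eliminating a Round}
Hiding a smaller instance from the first round is also the strategy of the broadcast lower bounds for matchings and independent sets \cite{AKZ22}. In our setting, linearity allows the vertices to choose the surrounding graph after they have spoken.

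\begin{lemma}\label{lm:elim}
Let $r\ge1$, $m\ge2$, and $n\ge m^2\mu$, with $\mu$ from Lemma~\ref{lm:linear}. Suppose a linear protocol solves separation on $n$ vertices with $r$ rounds, messages of $B$ bits, and error $\rho$. Then a linear protocol solves it on $m$ vertices with $r-1$ rounds, messages of $2B$ bits, and error $\rho+m^2\eta$. The same holds for binary protocols, with $\mu$ from Lemma~\ref{lm:binary}.
\end{lemma}
\begin{proof}
Let $G'$ be the input on $m$ vertices. Attach a separate mask to every pair of its vertices, and embed the resulting vertex set in $V$ by a shared random injection $\pi$. Let $X$ be a uniformly random subset of all embedded mask edges, and let $G=\pi(G')\cup X$. A path that crosses a mask has length more than $\alpha$. So a correct output for $G$ restricts to a correct output for $G'$.

The first board on input $G$ is $\Pi=\sigma(\pi(G'))+\sigma(X)$. Let $\tilde\Pi$ be an independent copy of $\sigma(X)$. Add the edges of $G'$ one at a time, and apply the hiding property to the mask of the current edge. The other masks add independent noise, which cannot increase the distance. Hence $\TV(\Pi,\tilde\Pi)\le m^2\eta$, on average over $\pi$ and the random bits of the given protocol.

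The new protocol samples $\tilde\Pi$ from shared randomness and treats it as the first board. If $r=1$, this determines the output. Otherwise, $\tilde\Pi$ determines the coefficients of the second round. In its own first round, the new protocol lets each vertex write the contributions of its edges in $\pi(G')$ to both the first and the second old round. This makes $\sigma(\pi(G'))$ public.

Using shared randomness, all vertices now sample $X$ conditioned on $\sigma(X)=\tilde\Pi-\sigma(\pi(G'))$. If this is impossible, they take $X=\emptyset$. Adding the contributions of $X$ gives the second old board. In every later round, the vertices write the contributions of $\pi(G')$, and everybody adds those of $X$.

The new protocol is linear, and it is binary if the old one is. Had it started from $\Pi$ instead of $\tilde\Pi$, it would have reproduced the distribution of the execution on $G$ exactly. So its error is at most $\rho+m^2\eta$.
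\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Without communication, separation on two vertices has error at least $1/2$. So the protocol has $r\ge1$ rounds. Set $m_0=2$ and $m_{i+1}=m_i^2\mu_i$, where $\mu_i$ is the value of $\mu$ for message length $2^rB$ and $\eta=1/(10rm_i^2)$. If $n\ge m_r$, then $r$ applications of Lemma~\ref{lm:elim} give a protocol without communication on two vertices, with error at most $1/3+1/10<1/2$. Hence $n<m_r$.

In the binary case, $\log m_{i+1}=O(\log m_i+r+\log(\alpha B))$. This gives $\log n\le2^{O(r)}\log(\alpha B)$, so $r=\Omega(\log K)$. In the linear case, $\log m_{i+1}=O(\ell)\cdot(\log m_i+r+\log B+\ell\log\ell)$. This gives $\log n\le\ell^{O(r)}\log(\alpha B)$, so $r=\Omega(\log K/\log\log\alpha)$.
\end{proof}

\section{Conclusion}
When broadcasts reach all vertices, the $k$ rounds of the random shift algorithm can be replaced by $O(\log k)$ rounds, and binary sketches cannot do better. The key step reduces the density of the open edges polynomially, in all subgraphs at once, with $O(\log n)$ bits per vertex. It also gives an exponential speed-up for connectivity in the standard Broadcast Congested Clique.

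Several questions remain. We do not know whether $O(\log\log n)$ rounds suffice in Theorem~\ref{thm:main}, whether it extends to minimum spanning trees, or whether Theorem~\ref{thm:lower} holds for non-linear protocols. Our algorithms use randomness and the common board. They do not settle the question of \cite{FGV21} whether the bounds of the random shift algorithm can be attained deterministically in the CONGEST model.

\appendix
\section{Implementation with Binary Sketches}\label{app}
Identify the vertices with distinct nonzero elements of a field of characteristic two and order $O(n)$. The \emph{$s$-syndrome} of a set $X$ is $(\sum_{x\in X}x^i)_{1\le i\le2s}$. It is $\mathbb F_2$-linear in $X$ and has $O(s\log n)$ bits. By the Vandermonde determinant, distinct sets of size at most $s$ have distinct syndromes.

\begin{proof}[Proof of Lemma~\ref{lm:peel}]
Each $u$ writes the $s$-syndrome of $N_J(u)$, and the parities of the intersections of $N_J(u)$ with $\lceil C\log n\rceil$ shared random sets. Suppose $V_i$ and all edges of $J$ not inside $V_i$ are known. By subtraction, everybody gets the same data for $N_J(u)\cap V_i$.

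Everybody looks for a set of size at most $s$ with this syndrome, and accepts it if the parities agree. If $|N_J(u)\cap V_i|\le s$, the correct set is found. A wrong set is accepted with probability at most $n^{-C}$. The at most $n^2$ tests of an error-free execution do not depend on the random sets. So w.h.p.\ there is no error, and we learn $V_{i+1}$ and all edges not inside it.
\end{proof}

Apart from Lemma~\ref{lm:peel}, the phases of Section~\ref{sec:alg} communicate only colors, draws, and the vertices $a(u)$. Take the colors and the choice of kept vertices from the shared randomness. Then a draw asks for a uniformly random element of $N(u)\cap S$, where $S$ is public. The vertex $a(u)$ is found by one such request for each of the $O(\log n)$ levels.

A request is answered by a standard $\ell_0$-sampler \cite{JST11}. Pad $V$ to a power of two and take a shared random order. For every prefix of length $2^j$, let $u$ write the $s$-syndrome of the part of $N(u)\cap S$ in this prefix, with $s=\lceil C\log n\rceil$. The probability that a prefix contains more than $s$ elements of $N(u)\cap S$, all in its second half, is at most $2^{-s}$. So w.h.p.\ the first nonzero syndrome reveals the first element of $N(u)\cap S$ in the order, and all syndromes vanish only if the set is empty. A request takes $O(\log^3n)$ bits, so each round of a phase takes $O(\log^4n)$ bits per vertex.

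\end{document}
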